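\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ALE}{\mathbb A}
\newcommand{\Gr}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Double-dimer arcs and the Arc Loop Ensemble]{Convergence of free boundary double-dimer arcs to the Arc Loop Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

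\begin{abstract}
The superposition of two independent dimer covers of the half-plane with a free boundary contains arcs joining pairs of boundary points. Berestycki, Lis and Qian conjectured that, for every monomer weight, these arcs converge to the Arc Loop Ensemble. We prove this in the Hausdorff topology, together with the joint convergence of the numbers of arcs separating given points. The main tool is the switching along paths that underlies Ciucu's free boundary version of graphical condensation. It bounds the probability that a loop and an arc nearly touch by a product of two correlations of gaps, and this allows us to identify the arcs as level lines of a Gaussian free field.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BLQ} Berestycki, Lis and Qian studied dimer covers of the upper half of the square lattice in which the vertices of the bottom row may stay unmatched. They showed that the height function converges to the Gaussian free field (GFF) with Neumann boundary conditions. When two independent such covers are superposed, one sees doubled edges, loops, and arcs with both ends on the free boundary. Guided by a coupling of the Neumann and Dirichlet fields due to Qian and Werner \cite{QW}, they conjectured that the arcs converge to the Arc Loop Ensemble (ALE).

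This is the free boundary counterpart of Kenyon's conjecture that double-dimer loops converge to $\mathrm{CLE}_4$, which was established in a topological sense in \cite{KenLoops}\cite{Dub}\cite{BC}\cite{BW}. For the arcs, the closest earlier work we know is that of Lis, Rey and Ryan \cite{LRR}. For two closely related models they gave a discrete form of the Qian--Werner coupling, and showed that certain statistics of the arcs tend to those of the ALE.

In this paper we prove the conjecture, in the sense made precise in Theorem \ref{main}: the union of the arcs converges to the ALE as a compact set, and so does the pattern in which the arcs separate any finite set of points.

Our starting point is Ciucu's extension \cite{Ciu} of Kuo's graphical condensation \cite{Kuo} to graphs with a free boundary. There one superposes two matchings, notes that every path ends at a deleted vertex or on the free boundary, and exchanges the two matchings along a path. In \cite{Ciu} this yields recurrences. We use it instead to reorient the arcs (Proposition \ref{det}) and to prove inequalities (Propositions \ref{inv} and \ref{arm}). The crucial one is Proposition \ref{arm}, where cutting a loop and the arcs near it, and switching along the pieces, creates gaps of charges $2$ and $-2$ in each matching. The decay of their correlation gives enough control near the arcs to show that the loops between them form a GFF with zero boundary values.

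Identifying a limit through its coupling with the GFF is the strategy of Schramm and Sheffield \cite{SS} and of Duminil-Copin, Lis and Qian \cite{DLQ}. The alternating orientation of the arcs comes from \cite{QW} and \cite{LRR}. Relating double-dimer connections to monomer correlations is also a known idea (see e.g.\ \cite{QT}).

\section{Statement of main results}

Fix $z>0$. Let $G=G_{L,L'}$ be the square grid on the cylinder $(\mathbb Z/L)\times\{1,\dots,L'\}$, with $L$ even. A \emph{matching} of $G$ is a set of disjoint edges covering all vertices outside row~$1$. Each uncovered vertex (\emph{monomer}) has weight $z$, and $\M_f(G)$ is the total weight. As usual, $\M$ counts perfect matchings. Letting $L'\to\infty$ and then $L\to\infty$ gives the free boundary dimer measure $\mu$ on $\mathbb Z\times\{1,2,\dots\}$ (see Lemma \ref{coup} and Remark 1).

Let $m_1,m_2$ be independent with law $\mu$. An \emph{arc} is a path of $m_1\cup m_2$ that starts at a monomer; we prolong its ends vertically to the real axis. Let $A_N$ be the union of $\mathbb R\cup\{\infty\}$ and of all arcs, scaled by $1/N$. For $\zeta,\zeta'$ in the upper half-plane $\HH$, let $d_N(\zeta,\zeta')$ be the number of arcs separating the faces that contain $N\zeta$ and $N\zeta'$.

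Let $\Gamma$ be the Dirichlet GFF in $\HH$, with covariance $\Gr(\zeta,\zeta')=\log|\zeta-\bar\zeta'|-\log|\zeta-\zeta'|$. Let $\tilde\Gamma$ be the Neumann GFF modulo constants, with covariance $-\log|\zeta-\bar\zeta'|-\log|\zeta-\zeta'|$. Write $\Gr_A$ for the Green function of $\HH\setminus A$ in the same normalization. Test functions belong to $C_c^\infty(\HH)$. We use the following known facts.

\begin{enumerate}
\item[(A1)] (\cite{ASW}) Let $A\supset\mathbb R\cup\{\infty\}$ be a random compact connected set of zero area, and let $\sigma:\HH\setminus A\to\{\pm1\}$ be locally constant. Suppose that, given $(A,\sigma)$, the field $\Gamma-\frac\pi2\sigma$ is centered Gaussian with covariance $\Gr_A$. Such a pair exists, is almost surely unique, and is a function of $\Gamma$. The set is the ALE, denoted $\ALE$.
\item[(A2)] (\cite{AS}\cite{QW}\cite{Bef}) The set $\ALE\cap\HH$ is a disjoint union of simple $\mathrm{SLE}_4$-type arcs with ends on $\mathbb R$. Finitely many of them meet any compact subset of $\HH$. Each borders two components of $\HH\setminus\ALE$, which have opposite signs, and each of its subarcs has Hausdorff dimension $3/2$.
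\item[(A3)] (\cite{ASW}) If $\operatorname{CR}$ is the conformal radius, $\log(2\operatorname{Im}\zeta/\operatorname{CR}(\zeta,\HH\setminus\ALE))$ has the law of the exit time of standard Brownian motion from $(-\frac\pi2,\frac\pi2)$. In particular $\PP(\dist(\zeta,\ALE)\le r)=O(r^{1/2})$.
\item[(A4)] (\cite{QW}) If the jumps $\pm\pi$ of $\frac\pi2\sigma$ across the arcs are replaced by independent uniform jumps $\pm\pi$, then $\Gamma$ becomes a Neumann GFF.
\end{enumerate}

Let $d(\zeta,\zeta')$ be the number of arcs of $\ALE$ separating $\zeta$ from $\zeta'$.

\begin{theo}\label{main}
For every $z>0$, all arcs of $m_1\cup m_2$ are almost surely finite. For any $\zeta_1,\dots,\zeta_n\in\HH$ we have
\[
\bigl(A_N,(d_N(\zeta_j,\zeta_k))_{j,k}\bigr)\longrightarrow\bigl(\ALE,(d(\zeta_j,\zeta_k))_{j,k}\bigr),\qquad N\to\infty,
\]
in law, where compact sets carry the Hausdorff metric of the Riemann sphere.
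\end{theo}

\begin{cor}
For $\zeta\in\HH$, the variable $\log(2\operatorname{Im}\zeta/\operatorname{CR}(\zeta,\HH\setminus A_N))$ converges in law to the exit time of Brownian motion from $(-\frac\pi2,\frac\pi2)$.
\end{cor}

\begin{proof}
Hausdorff convergence implies Carath\'eodory convergence of the component of $\zeta$, so (A3) applies.
\end{proof}

\section{The coupling function and correlations of gaps}

Write vertices as $u=x+iy$, and set $\chi(u)=(-1)^{x+y}$ and $\nu(u)=(-1)^y$. Call $u$ black if $\chi(u)=1$. Cut the cylinder along a vertical seam opposite the origin. For neighbors put $K(u,v)=v-u\in\{\pm1,\pm i\}$, with the sign reversed across the seam. Let $S$ be supported on row $1$, with entries $-(-1)^{x+x'}\sgn(x'-x)$. Put $\cK=K+z^2S$ and $P=\cK^{-1}$. The next lemma is a case of the formula of Giuliani, Jauslin and Lieb \cite{GJL}.

\begin{lem}\label{pf}
Each matching contributes to $\Pf\cK$ its weight times a common phase.
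\end{lem}

\begin{proof}
Up to factors $i$ attached to the vertices of even rows, $K$ is the matrix of a Kasteleyn orientation: vertical edges point up, and horizontal ones point right in odd rows and left in even rows (reversed on the seam). For monomers $x_1<\dots<x_{2k}$, the Pfaffian of the corresponding minor of $S$ is $S(x_1,x_2)\cdots S(x_{2k-1},x_{2k})$. Draw these $k$ chords below row $1$, oriented according to $S$. Each new face is clockwise odd. By Kasteleyn's theorem for the enlarged graph, our term has the same phase as the perfect matchings of~$G$.
\end{proof}

\begin{lem}\label{coup}
As $L'\to\infty$ and then $L\to\infty$, $P$ tends to $P_0+P_1$. Here $P_0$ inverts $K$ on $\mathbb Z^2$ and vanishes on pairs of equal color, and
\begin{equation}\label{asym}
\begin{aligned}
P_0(u,v)&=\frac{1-\chi(u)\chi(v)}{4\pi}\Bigl(\frac1{u-v}+\frac{\nu(u)\nu(v)}{\bar u-\bar v}\Bigr)+O(|u-v|^{-2}),\\
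P_1(u,v)&=-\frac{1+\chi(u)\chi(v)}{4\pi}\Bigl(\frac{\nu(v)}{u-\bar v}+\frac{\nu(u)}{\bar u-v}\Bigr)+O(|u-\bar v|^{-2}).
\end{aligned}
\end{equation}
Let $s_n=\E(-1)^{k_n}$, where $k_n$ counts the monomers among $n$ consecutive vertices of row $1$. Then $s_n$ also has a limit, and this limit tends to $0$ as $n\to\infty$.
\end{lem}

\begin{proof}
On $e^{i\theta x}f(y)$ with $e^{iL\theta}=-1$, the matrix $\cK$ acts by
\[
f\mapsto i\bigl[f(y+1)-f(y-1)+2\sin\theta\,f(y)+t\one_{y=1}f(1)\bigr],\qquad t=z^2\tan(\theta/2),
\]
where $f(0)=f(L'+1)=0$. For $0<\theta<\pi$ the bracket is an antisymmetric matrix plus a diagonal one that is at least $2\sin\theta$. Its inverse therefore converges to the inverse on the half-line. Put $\rho=\sqrt{1+\sin^2\theta}-\sin\theta$ and $\kappa=(t/\rho-1)/(1+t\rho)$. Let $\gamma(n)$ be $\rho^n$ for $n\ge0$ and $(-\rho)^{-n}$ for $n<0$. Solving the recurrence, and pairing $\theta$ with $-\theta$, we find that $P(x+iy,x'+iy')$ tends to
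\[
\frac1{2\pi i}\int_0^\pi\Bigl(e^{i\theta(x-x')}-(-1)^{y+y'}e^{-i\theta(x-x')}\Bigr)\frac{\gamma(y-y')+(-1)^{y'}\kappa\rho^{y+y'}}{\rho+\rho^{-1}}\,d\theta .
\]
The two terms of the numerator define $P_0$ and $P_1$. The substitution $\theta\mapsto\pi-\theta$ gives the claim about colors. For smooth $a$, integer $X$ and $Y\ge0$, integration by parts gives
\[
\int_0^\pi e^{i\theta X}\rho^Ya(\theta)\,d\theta=\frac{a(0)}{Y-iX}+\frac{(-1)^Xa(\pi)}{Y+iX}+O\Bigl(\frac1{X^2+Y^2}\Bigr).
\]
Since $\kappa$ is smooth, with $\kappa(0)=-1$ and $\kappa(\pi)=1$, we obtain \eqref{asym}.

Let $a$ and $b$ be the restrictions of the vector $((-1)^x)$ to the first $n$ vertices of row $1$ and to the remaining ones. Negating the monomer weights on the former adds $2z^2(ab^T-ba^T)$ to $\cK$. Thus $s_n=1+2z^2(a+b)^TPa$. With $\varphi=\pi-\theta$, this tends to
\[
1-\frac{z^2}\pi\int_0^\pi\frac{\sin n\varphi}{\sin^2(\varphi/2)}\,\frac{d\varphi}{\rho^{-1}+z^2\cot(\varphi/2)} .
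\]
The integrand is $\sin n\varphi$ times $2/(z^2\varphi)$ plus $\sin n\varphi$ times a bounded function. Hence the expression tends to $0$ as $n\to\infty$.
\end{proof}

Edge probabilities are Pfaffians of $P$, so $\mu$ exists and is mixing under horizontal translations.

\medskip
\noindent{\bf Remark 1.} In \cite{BLQ} the half-plane is approached through rectangles, and asymptotics of the form \eqref{asym} are derived by random walk methods. The measure is the same. In both cases it is the Pfaffian process given by a horizontally invariant inverse of $\cK$ that decays at infinity, and the Fourier transform shows that there is only one such inverse.
\medskip

Until the last step of Section \ref{sproof} we work on cylinders $G=G_N$. We take them so large that $P(u,v)$ and $s_n$ are within $e^{-N}$ of their limits for $|u|,|v|,n\le N^2$. All points under consideration lie in this window. Constants $c,C>0$ do not depend on $N$.

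\begin{lem}\label{gap}
{\rm(a)} For every set $T$ of vertices, $\M_f(G\setminus T)\le\M_f(G)$.

{\rm(b)} Let $T$ consist of two black vertices within distance $r$ of $p_1$ and two white vertices within distance $r$ of $p_2$. If $|p_1-p_2|$, $\operatorname{Im}p_1$ and $\operatorname{Im}p_2$ are at least $R$, and $1\le r^2\le cR$, then $\M_f(G\setminus T)\le Cr^4R^{-2}\M_f(G)$.
\end{lem}

\begin{proof}
(a) This is a chessboard estimate in the sense of \cite{FILS}. The transfer matrix $V_X$ of a column with the set $X$ removed is real and symmetric. As $L$ is even, H\"older's inequality gives
\[
\M_f(G\setminus T)=\operatorname{tr}\prod_xV_{T_x}\le\prod_x\bigl(\operatorname{tr}V_{T_x}^L\bigr)^{1/L}.
\]
Now $\operatorname{tr}V_X^L$ is the weight of the matchings of $G$ with entire rows removed. These rows can be matched horizontally, so it is at most $\M_f(G)$.

(b) Join the two vertices near $p_j$ by a dual path of length $O(r)$, and reverse the sign of $K$ on the set $\mathcal E_j$ of edges it crosses. This restores Kasteleyn's condition on $G\setminus T$, which has perfect matchings, so the proof of Lemma \ref{pf} applies to it. Use Grassmann variables, with $\langle\psi_{v_1}\cdots\psi_{v_n}\rangle_P=\Pf(P(v_j,v_k))$. Then
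\[
\frac{\M_f(G\setminus T)}{\M_f(G)}=|\langle O_1O_2\rangle_P|,\qquad O_j=\psi_{T_j}e^{q_j},\quad q_j=2\sum_{uv\in\mathcal E_j}K(u,v)\psi_u\psi_v,
\]
where $T_j$ is the pair near $p_j$ and $\psi_{T'}=\prod_{v\in T'}\psi_v$. For any $T'$, $\langle\psi_{T'}e^{q_j}\rangle_P$ is a signed count of matchings of $G\setminus T'$ divided by $\M_f(G)$. By (a) its modulus is at most $1$. Passing to the half-plane and translating upward to infinity, we get $|\langle\psi_{T'}e^{q_j}\rangle_{P_0}|\le1$.

The $O(r)$ vertices involved form two clusters. On them write $P=P'+P''$, where $P'$ equals $P_0$ within each cluster and $0$ between them. By \eqref{asym} the entries of $P''$ are $O(1/R)$. The addition formula for Pfaffians gives
\[
\langle O_1O_2\rangle_P=\sum_{U_1,U_2}\pm\Pf(P''_{U_1\cup U_2})\,\langle\partial_{U_1}O_1\rangle_{P_0}\langle\partial_{U_2}O_2\rangle_{P_0},
\]
where $U_j$ runs over the subsets of cluster $j$. Each derivative removes a factor $\psi_v$ or brings down at most four terms of $q_j$. Hence $|\langle\partial_{U_j}O_j\rangle_{P_0}|\le9^{|U_j|}$. Every monomial of $O_j$ has an excess of two vertices of one color, and $P_0$ pairs only opposite colors. So only terms with $|U_1|,|U_2|\ge2$ survive, and their sum is at most
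\[
\sum_{k\ge2}\frac{(Cr)^{2k}}{(2k)!}\,(2k-1)!!\,R^{-k}\le C'r^4R^{-2}.\qedhere
\]
\end{proof}

\section{Switching along paths}

Embed $G$ in the plane with the face below row $1$ as the outer face. The superposition of $m_1$ and $m_2$ consists of doubled edges, loops, arcs, and isolated vertices in row $1$. Direct $m_1$ from white to black and $m_2$ from black to white. Switching along a loop or an arc reverses it and preserves the weight. Hence, given the undirected picture, the directions are independent and uniform.

A directed picture has a height function on the faces, including the unit squares below row $1$. It increases by $\pi$ when a curve is crossed from its right to its left. Call this function $\tilde h$; it is defined up to a constant. Let $h^\circ=\pi\sum_\ell\pm\one_{\operatorname{int}\ell}$ be the contribution of the loops.

Now color the regions between the arcs alternately by $\sigma=\pm1$, choosing one of the two colorings by a fair coin. Redirect every arc so that $\sigma=1$ on its left. Sources and sinks then alternate along row $1$. We call this the \emph{alternating picture}; its height function is
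\[
h=h^\circ+\tfrac\pi2\sigma .
\]
An alternating picture with $k$ arcs and $j$ isolated vertices, together with its $\sigma$, has probability
\begin{equation}\label{wt}
2^{k-1}z^{2k+2j}/\M_f(G)^2 .
\end{equation}

\begin{prop}\label{det}
Distinct directed edges $u_j\to v_j$ all belong to the alternating picture with probability $\prod_jK(u_j,v_j)\cdot\det(P(v_j,u_k))$.
\end{prop}

\begin{proof}
Expand $\det\cK=\sum_{I,J}\pm z^{2|I|}\det S_{I,J}\det K_{I^c,J^c}$. The terms of the last factor are the directed pictures with sinks $I\setminus J$, sources $J\setminus I$ and isolated vertices $I\cap J$. Put $k=|I\setminus J|$. If $k=0$, then $|\det S_{I,J}|\le1$.

Let $k\ge1$. In the matrix $(\sgn(x'-x))_{x\in I,x'\in J}$, replace the rows by the differences of consecutive rows and the sum of the first and last. This multiplies the determinant by $\pm2$. The new rows correspond to the cyclic intervals between consecutive points of $I$. A column from $J\setminus I$ has a single entry $\pm2$, and a column from $I\cap J$ has entries $\pm1$ in the two adjacent intervals. A nonzero term exists precisely when $I\setminus J$ and $J\setminus I$ alternate, and it is then unique. So $|\det S_{I,J}|$ is $2^{k-1}$ in this case and $0$ otherwise.

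By \eqref{wt}, the moduli of all the terms add up to at most $\M_f(G)^2=|\det\cK|$. Therefore the terms have a common phase and are proportional to the probabilities of the pictures. Differentiating with respect to the entries of $K$ gives the statement.
\end{proof}

We use two kinds of conditioning. Let $\cF$ be generated by $\sigma$, the undirected arcs and the isolated vertices, and let $\Omega$ be the graph left after removing the arcs and the isolated vertices. Given $\cF$, the restrictions of $m_1,m_2$ to $\Omega$ are independent uniform perfect matchings.

Next, let $Q$ be a lattice square avoiding row $1$. Let $\cF_Q$ be generated by $\sigma$ below row $1$ and by the edges of the alternating picture that are not contained in $Q$. By \eqref{wt}, given $\cF_Q$, the white-to-black and the black-to-white edges in $Q$ are independent uniform perfect matchings of two graphs $\Omega^+,\Omega^-$. These arise from $Q$ by deleting boundary vertices.

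\begin{prop}\label{inv}
For $\Omega'\in\{\Omega,\Omega^+,\Omega^-\}$, $b$ black and $w$ white, we have
\[
\E\bigl[\,|K_{\Omega'}^{-1}(b,w)|\,\one_{b,w\in\Omega'}\bigr]\le2 .
\]
\end{prop}

\begin{proof}
We have $|K_{\Omega'}^{-1}(b,w)|\le\M(\Omega'\setminus\{b,w\})/\M(\Omega')$. The expectation of this ratio is $W/\M_f(G)^2$, where $W$ is the total weight of the pictures obtained when one matching of $\Omega'$ is replaced by a matching of $\Omega'\setminus\{b,w\}$. For $\Omega$ it is clear that $W\le\M_f(G\setminus\{b,w\})\M_f(G)$.

For $\Omega^\pm$, forget the directions. Suppose the result has $l$ loops, $j$ isolated vertices and $2k$ path ends in row $1$. By \eqref{wt} it contributes at most $2^{l+k}z^{2k+2j}$ to $W$. Either one path joins $b$ to $w$, or two paths join them to row $1$. In both cases these paths can be split between a matching of $G\setminus\{b,w\}$ and a matching of $G$. The loops and the remaining arcs, at least $k-1$ in number, can be switched freely. Thus $W\le2\M_f(G\setminus\{b,w\})\M_f(G)$, and Lemma \ref{gap}(a) applies.
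\end{proof}

\begin{prop}\label{arm}
Let $p_1,p_2$ be faces, with $r,R$ as in Lemma \ref{gap}{\rm(b)}. Let $n(p_1,p_2)$ be the number of loops surrounding both. Then
\[
\E\bigl[n(p_1,p_2)\,;\ \text{each }p_j\text{ is within distance }r\text{ of an arc}\bigr]\le Cr^{16}R^{-4}.
\]
\end{prop}

\begin{proof}
Such a loop separates $p_j$ from the arcs, so it passes within distance $r$ of $p_j$. There are $O(r^8)$ ways to choose edges $e_j,e_j'$ near $p_j$ for $j=1,2$. It suffices to bound by $Cr^8R^{-4}$ the probability that $e_1,e_2$ lie on one loop and $e_1',e_2'$ lie on arcs.

Delete these four edges. Every resulting piece joins two different places among the following three: the vicinity of $p_1$, the vicinity of $p_2$, and row $1$. Switch along pieces so that all of them point away from $p_1$ and toward $p_2$. Now $m_1$ misses two black vertices near $p_1$ and two white vertices near $p_2$, while $m_2$ misses the other four endpoints. The weight is unchanged, and the map is at most $8$-to-$1$. Apply Lemma \ref{gap}(b) to both matchings.
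\end{proof}

\section{The two height functions}

Let $h_N(\zeta)$ be the value of $h$ on the face containing $N\zeta$, and define $\tilde h_N$, $h_N^\circ$, $\sigma_N$ likewise. The following computation follows Kenyon \cite{KenGFF}. Its Neumann part is the main theorem of~\cite{BLQ}.

\begin{prop}\label{gff}
We have $\E|h(p)|^n\le C_n(\log N)^n$ for $|p|=O(N)$. For every test function $f$, $(h_N,f)\to(\Gamma,f)$ in law and in moments. If $\int f=0$, the same holds for $(\tilde h_N,f)$ and $(\tilde\Gamma,f)$.
\end{prop}

\begin{proof}
The increment of $h$ along the dual step $i(v-u)$ that crosses the edge $uv$ is $\pi(\one_{u\to v}-\one_{v\to u})$. By Proposition \ref{det} and antisymmetry, the joint cumulant of these increments for $n$ disjoint edges $u_jv_j$ is
\begin{equation}\label{cum}
(-1)^{n-1}\pi^n\prod_jK(u_j,v_j)\sum_\tau\sum\prod_jP(v_j',u_{\tau(j)}').
\end{equation}
Here $\tau$ runs over the $n$-cycles, and $(u_j',v_j')$ over the two orderings of each edge. For $n=1$ this is $0$.

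Given faces $p,p'$, take $n$ dual paths between their $O(1)$-neighborhoods that move apart linearly from both ends. If $t_j-1$ is the distance along path $j$ to its nearer end, \eqref{cum} is $O(\prod_j1/t_j)$. So the product of the $n$ increments has expectation $O((\log N)^n)$. Each increment is $h(p)-h(p')+O(1)$. Taking $n$ even, this bounds the moments of $h(p)-h(p')$, and those of $h(p)$ because $|h|=\pi/2$ below row $1$.

Let $u^0=u$, $u^1=\bar u$, and put $\omega_{0\epsilon}=(-\nu)^\epsilon$ and $\omega_{1\epsilon}=i\chi\nu^\epsilon$. Then \eqref{asym} reads
\[
4\pi P(u,v)=\sum_{a,\epsilon,\epsilon'\in\{0,1\}}\frac{\omega_{a\epsilon}(u)\,\omega_{a\epsilon'}(v)}{u^\epsilon-v^{\epsilon'}}+O(|u-v|^{-2}).
\]
On substitution in \eqref{cum}, an edge $uv$ receives a factor $K(u,v)[\omega(u)\omega'(v)+\omega(v)\omega'(u)]$, where $\omega,\omega'$ are among the four functions $\omega_{a\epsilon}$. These are multiples of the four characters of $(\mathbb Z/2)^2$. If $\omega\ne\omega'$, the factor therefore vanishes or alternates in sign along a straight dual path. If $\omega=\omega'=\omega_{a\epsilon}$, it equals $2(v-u)^\epsilon$.

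Take points $\xi_j\in[0,1]$ and $\zeta_j\in\operatorname{supp}f$ at mutual distances at least $s$. Join $\xi_j$ to $\zeta_j$ by paths with $O(1)$ horizontal and vertical pieces, at mutual distances at least $cs$. The joint cumulant of the $h_N(\zeta_j)-h_N(\xi_j)$ is then
\begin{equation}\label{lim}
2(-1)^{n-1}\Bigl(\frac{-i}2\Bigr)^n\sum_{\epsilon\in\{0,1\}^n}\prod_j(-1)^{\epsilon_j}\int\!\cdots\!\int\sum_\tau\prod_j\frac{d\eta_j^{\epsilon_j}}{\eta_j^{\epsilon_j}-\eta_{\tau(j)}^{\epsilon_{\tau(j)}}}+O\Bigl(\frac{1}{Ns^{n+1}}\Bigr),
\end{equation}
with $\eta_j$ running along path $j$. For $n\ge3$ the sum over $\tau$ is zero, since the insertions of $n$ into a fixed $(n-1)$-cycle give a telescoping sum. For $n=2$ the integrand is the mixed differential of $\Gr$, and the main term is $\Gr(\zeta_1,\zeta_2)$.

Integrate the corresponding moments against $\prod_jf(\zeta_j)\,d\zeta_j\,d\xi_j$. For small $c$, the region $s<N^{-c}$ is negligible by the logarithmic bound. So the moments of $(h_N,f)-\frac\pi2\int f\cdot\int_0^1\sigma_N(\xi)\,d\xi$ tend to those of $(\Gamma,f)$. Two values of $\sigma$ below row $1$ at distance $n$ have correlation $s_n^2$. By Lemma \ref{coup}, the bounded variable $\int_0^1\sigma_N$ tends to $0$ in $L^2$. This proves the claim for $h$.

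The odd cumulants of $\tilde h$ vanish. By Lemma \ref{pf} and $\log\Pf=\frac12\log\det$, the even ones are given by \eqref{cum} with extra factors $\chi(u_j')$. We have $\chi\omega_{0\epsilon}=-i(-1)^\epsilon\omega_{1\epsilon}$ and $\chi\omega_{1\epsilon}=i(-1)^\epsilon\omega_{0\epsilon}$. So $a$ now alternates around $\tau$, and we obtain \eqref{lim} without the factor $\prod_j(-1)^{\epsilon_j}$. This gives the Neumann covariance.
\end{proof}

\section{Conditional means and covariances}

Call a function $F$ on the vertices of one color \emph{holomorphic} in a region if $KF=0$ there. It is then discrete harmonic on each coset of $2\mathbb Z^2$. If $\Phi(b,w)$ is holomorphic in each variable, the flow $K(w,b)\Phi(b,w)$ from $w$ to $b$ is divergence free. So it has a \emph{stream function} $H$ on the faces:
\[
H(p+s)-H(p)=-is\,\Phi(b,w),\qquad s\in\{\pm1,\pm i\},
\]
where $bw$ is the edge crossed. Put
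\[
\hat H(p)=\tfrac12\bigl(H(p)+H(p+1+i)\bigr),\qquad \cL H(p)=\sum_{s\in\{\pm1,\pm i\}}\bigl(H(p+2s)-H(p)\bigr).
\]

\begin{lem}\label{third}
If $\Phi$ is holomorphic in each variable in the disc $B_r$ of radius $r\ge C$ about $p$, then $|\cL\hat H(p)|\le Cr^{-3}\max_{B_r\times B_r}|\Phi|$.
\end{lem}

\begin{proof}
Place the origin at $p$, and let $F$ be holomorphic with $|F|\le1$ in $B_r$. By the interior estimates for discrete harmonic functions, $F=f+\nu g+O(r^{-3})$ at bounded distance from $p$. Here $f,g$ are quadratic polynomials in $u,\bar u$, depending linearly on $F$, whose terms of degree $a$ are $O(r^{-a})$. Since $K(f+\nu g)=4\bar\partial f+4\nu\partial g$, we may take $f$ to be a polynomial in $u$ and $g$ a polynomial in $\bar u$.

Apply this in both variables. It remains to show that $\cL\hat H(p)=0$ when $\Phi$ is a product of two functions of the types $u^a$ and $\nu\bar u^a$, of total degree at most $2$. Call the product \emph{mixed} if the two types differ. The quantity $\cL H(p)$ is a sum over four arms, each crossing two edges. The half-turn about $p$ preserves colors and negates both $s$ and $\nu$. Hence $\cL H(p)=0$ for unmixed products of even degree and for mixed products of degree $1$. For the mixed product of degree $0$, the two edges of each arm cancel. For unmixed products of degree $1$, the horizontal arms cancel the vertical ones.

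For mixed products of degree $2$, it follows that moving the origin does not change $\cL H$. Translation by $1+i$ preserves colors and negates $\nu$, so $\cL H(p+1+i)=-\cL H(p)$.
\end{proof}

\begin{prop}\label{mean}
Let $Q\subset\HH$ be a closed square and $\phi$ a test function supported in its interior. Then $\E[(h_N,\Delta\phi)\mid\cF_{NQ}]\to0$ in $L^1$.
\end{prop}

\begin{proof}
The function $H=\E[h\mid\cF_{NQ}]$ is a stream function of $\Phi=\pi(K_{\Omega^+}^{-1}-K_{\Omega^-}^{-1})$, which is holomorphic inside $NQ$. By harmonicity, its maximum over a smaller square is at most a constant times its mean modulus. This has bounded expectation by Proposition \ref{inv}. By Lemma \ref{third}, $\sum_p\phi(p/N)\cL\hat H(p)$ is $O(1/N)$ in $L^1$. Sum by parts and use $\E|h(p)|\le C\log N$.
\end{proof}

Near the arcs we only have polynomial bounds on $K_\Omega^{-1}$. The next lemma shows that for products these suffice.

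\begin{lem}\label{prod}
For each $\eta>0$ there is $c>0$ such that the following holds for large $N$. Let $N^\eta\le r\le N^2$, and let $F_1,F_2$ be holomorphic in $B_r$, with $F_j=\nu\bar F_j$ and $|F_j|\le N^{10}$. Suppose that the stream function of $F_1(b)F_2(w)$ has oscillation at most $M$, where $M\ge N^{-2}$. Then
\[
\max_{B_{cr}}|F_1|\,\max_{B_{cr}}|F_2|\le N^\eta M/r .
\]
\end{lem}

\begin{proof}
Fix an integer $k\ge288/\eta$, and put $c=8^{-k}$, $\theta=N^{-24/k}$ and $\Pi(s)=\max_{B_s}|F_1|\max_{B_s}|F_2|$. We may assume that $\Pi(cr)\ge N^{-4}$. Then $\Pi(s)\ge\theta\,\Pi(8s)$ for some $s=8^{-j}r$ with $1\le j\le k$. Divide each $F_j$ by its maximum modulus on $B_{8s}$, so that $\max_{B_s}|F_j|\ge\theta$.

Let $F_j'$ be $F_j$ restricted to $B_{7s}$ and extended by $0$. The identity $F_j'=P_0KF_j'$ and \eqref{asym} give $F_j=f_j+\nu\bar f_j+O(1/s)$ on $B_{5s}$, where $f_j$ is holomorphic in the usual sense and $|f_j|\le C$. In the product $F_1(b)F_2(w)$ the cross terms alternate along straight dual paths. Therefore the stream function is $2\operatorname{Im}\int f_1f_2+O(1)$ on $B_{4s}$. The gradient estimate for harmonic functions yields
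\[
\max_{B_{2s}}|f_1f_2|\le C\bigl(M/\Pi(8s)+1\bigr)/s .
\]
On the other hand, $\log|f_j|$ is subharmonic, bounded above, and at least $\log(\theta/4)$ somewhere in $B_s$. By Poisson's formula its mean over $\partial B_{2s}$ is at least $3\log\theta-C$. So $\max_{B_{2s}}|f_1f_2|\ge\theta^6/C\ge N^{-\eta/2}/C$. As $sN^{-\eta/2}\to\infty$, we conclude that $\Pi(8s)\le CN^{\eta/2}M/s$.
\end{proof}

By the gauge change in Lemma \ref{pf}, each row and column of $K_\Omega^{-1}$ satisfies $F=\nu\bar F$ up to a constant phase. Define
\[
c(p,q)=\E[h^\circ(p)h^\circ(q)\mid\cF]=\pi^2\E[n(p,q)\mid\cF]\ge0,
\]
and $c_N(f,g)=\E[(h_N^\circ,f)(h_N^\circ,g)\mid\cF]$. We now show that this covariance vanishes at the arcs.

\begin{prop}\label{bdry}
There is $\beta\in(0,1)$ with the following property. Let $D$ be a closed disc with $20D\subset\HH$. Let $f,g,f_0\ge0$ be test functions with $f$ supported in $D$, $g$ supported off $20D$, and $f_0\ge\one_{6D}$. Then
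\[
c_N(f,g)\le C_D\,c_N(f_0,g)\int f(\zeta)\dist(\zeta,A_N)^\beta\,d\zeta+\varepsilon_N,\qquad\E|\varepsilon_N|\to0 .
\]
\end{prop}

\begin{proof}
We take $\beta$ from the weak Beurling estimate: simple random walk crosses an annulus of radii $r<R$, in either direction, without hitting a given connected set that crosses it, with probability at most $C(r/R)^\beta$. Put $\alpha=\beta/22$, $\eta=\alpha/4$, $r_0=N^\alpha$ and $R=N^{1-\alpha}$.

Fix a face $q\in N\operatorname{supp}g$ and let $H=c(\cdot,q)$; all bounds will be uniform in $q$. Let $Z$ be the union of the arcs and row $1$, and let $\delta(p)=\dist(p,Z)$. By Proposition \ref{inv}, $|K_\Omega^{-1}|\le N^{10}$ throughout the window, except with probability $O(N^{-2})$. Since always $H\le CN$, we may discard the exceptional event.

\emph{Step 1.} We claim that
\begin{equation}\label{harm}
|\cL\hat H(p)|\le N^{3\eta}\delta(p)^{-3}\qquad\text{for }p\in5ND\text{ with }\delta(p)\ge r_0 .
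\end{equation}
Let $B$ be the disc about $p$ of radius $r=c\,\delta(p)$, with $c$ so small that $10B$ avoids $Z$ and $q$. Follow the segment from $q$ to the nearest point of $Z$, going around $2B$ if necessary. This gives a dual path from $q$ to a face where $h^\circ=0$. The edges $e'$ that it crosses satisfy $\sum1/\delta(e')\le C\log N$, where $\delta(e')=1+\dist(e',Z\cup B)$.

For an edge $e=wb$ of $\Omega$, put $J_e=\one_{e\in m_1}-\one_{e\in m_2}$ and $H_e=\E[h^\circ J_e\mid\cF]$. Only the loop through $e$ contributes, so $|H_e|\le\pi$. Also $H=\pi\sum_{e'}\pm H_{e'}$, summed over the edges of $\Omega$ crossed by our path. For disjoint edges $e=wb$ and $e'=w'b'$ we have
\[
\E[J_eJ_{e'}\mid\cF]=-2K(w,b)K(w',b')K_\Omega^{-1}(b,w')K_\Omega^{-1}(b',w).
\]
So away from $e$ and $Z$, $H_e$ is the stream function of a product of two holomorphic functions.

For $e$ in $B$, apply Lemma \ref{prod} to $H_e$ in the disc of radius $\delta(e')/3$ about $e'$. We get $|\E[J_eJ_{e'}\mid\cF]|\le CN^\eta/\delta(e')$, a bound that is trivial if $\delta(e')<3N^\eta$. Hence $H_{e'}$ has oscillation at most $CrN^\eta/\delta(e')$ on $B$. Now Lemmas \ref{prod} and \ref{third}, applied to $H_{e'}$ in $B$, give $|\cL\hat H_{e'}(p)|\le CN^{2\eta}r^{-3}/\delta(e')$. Summing over $e'$ proves \eqref{harm}.

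\emph{Step 2.} Assume $\int f=1$. Start a random walk with steps $\pm2,\pm2i$ at the face containing $N\zeta$, where $\zeta$ has density $f$. Stop it when $\delta\le r_0$, or when it leaves a square concentric with $ND$ whose half-side is uniformly distributed between two and three times the radius of $ND$. As $H\ge0$, we have $H\le2\hat H$. So it suffices to bound the mean initial value of $\hat H$.

From any point with $\delta\le2r$, the walk is stopped within $Cr^2$ steps with probability at least $c$. It therefore spends expected time $O(r^2)$ in $\{r\le\delta\le2r\}$. By \eqref{harm}, summed over dyadic $r\ge r_0$, the mean initial and final values of $\hat H$ differ by $O(N^{3\eta}/r_0)=o(1)$.

By the Beurling estimate, the usual bound on the Poisson kernel, and the averaging over the square, the walk from $p$ leaves the square at a given face with probability at most $C(\delta(p)/N)^\beta N^{-2}$. After integration against $g$, these exits give the first term of the statement.

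\emph{Step 3.} Let $\varpi$ be the subprobability law of the final position on the event $\delta\le r_0$, averaged with its translate by $1+i$. By the Beurling estimate and the boundedness of $f$, a disc of radius $r\ge r_0$ has $\varpi$-mass at most $C(r/N)^\beta$. The remaining contribution has expectation
\[
\pi^2\,\E\sum_\ell\varpi(\operatorname{int}\ell)\le\pi^2\bigl(\E\,n(q,q)\bigr)^{1/2}\Bigl(\E\sum_\ell\varpi(\operatorname{int}\ell)^2\Bigr)^{1/2},
\]
where $\ell$ runs over the loops surrounding $q$. By Proposition \ref{gff}, $\E\,n(q,q)\le C\log^2N$. Write $\varpi(\operatorname{int}\ell)^2$ as a sum over pairs of faces. Pairs at distance less than $R$ contribute at most $C(R/N)^\beta\log^2N$ to the last expectation. By Proposition \ref{arm}, the other pairs contribute at most
\[
CN^4(r_0/N)^{2\beta}\,r_0^{16}R^{-4}\le CN^{22\alpha-2\beta}=CN^{-\beta}.
\]
So the remaining contribution tends to $0$ in $L^1$.
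\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

Fix a countable dense subset of $\HH$ containing $\zeta_1,\dots,\zeta_n$, and regard $d_N$ as an array on it with values in $\{0,1,\dots,\infty\}$. Give $\sigma_N$ the weak-$*$ topology of $L^\infty$. By compactness and Proposition \ref{gff}, every subsequence has a further subsequence along which
\[
(A_N,\sigma_N,d_N,h_N,\tilde h_N)\longrightarrow(A,\sigma,d',\Gamma,\tilde\Gamma)
\]
in law. The set $A$ is connected, and $\sigma$ is a constant $\pm1$ on each component of $O=\HH\setminus A$. Let $\cA$ be generated by $(A,\sigma,d')$, and put $\Gamma^\circ=\Gamma-\frac\pi2\sigma$. Proposition \ref{gff} supplies the uniform integrability needed for the limits below. In particular $\E[\Gamma^\circ\mid\cA]=0$.

\medskip
\emph{Step 1: The field away from $A$.} Let $U$ be open with compact closure in $\HH$, and let $Y$ be a bounded continuous function of $(A,\sigma,d')$ that vanishes when $A$ is close to $U$. For each closed square $Q\subset U$, the discrete version of $Y$ is $\cF_{NQ}$-measurable, since the arcs can be followed from row $1$ until they reach $NQ$. Proposition \ref{mean} gives
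\begin{equation}\label{zero}
\E\bigl[Y(\Gamma,\Delta\phi)e^{i(\Gamma,g)}\bigr]=0
\end{equation}
whenever $\phi$ is supported inside $Q$ and $g$ is supported off $Q$.

Now let $\phi\in C_c^\infty(U)$, let $g$ be any test function, and put $X=(\Gamma,\Delta\phi)$. Use a smooth partition of unity to write $\phi$ as a sum of $O(\epsilon^{-2})$ functions $\phi_j$ supported inside squares $Q_j$ of side $\epsilon$. Let $g_j$ be uniformly bounded test functions, equal to $g$ on $2Q_j$ and supported in $3Q_j$. Put $X_j=(\Gamma,\Delta\phi_j)$ and $W_j=(\Gamma,g_j)$. Then $\E X_j^2=O(1)$ and $\E W_j^2=O(\epsilon^4|\log\epsilon|)$. Applying \eqref{zero} to $\phi_j$ and $g-g_j$, and expanding $e^{-iW_j}$, we get
\[
\E\bigl[YXe^{i(\Gamma,g)}\bigr]=i\,\E\Bigl[Ye^{i(\Gamma,g)}\sum_jX_jW_j\Bigr]+O(\epsilon^2|\log\epsilon|).
\]
The sum has mean $-2\pi\int\phi g$. Its variance is $O(\epsilon^2|\log\epsilon|)$ by Wick's formula, because $X_j$ is uncorrelated with $X_k$ and $W_k$ unless $Q_j$ meets $3Q_k$. Thus
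\[
\E\bigl[YXe^{i(\Gamma,g)}\bigr]=-2\pi i\Bigl(\int\phi g\Bigr)\E\bigl[Ye^{i(\Gamma,g)}\bigr].
\]
The choice $g=t\Delta\phi$ gives a differential equation for the conditional characteristic function of $X$. Differentiating at $g=0$ gives a conditional covariance. Moreover $(\sigma,\Delta\phi)=0$ when $\operatorname{supp}\phi\subset O$. Writing $\cC(f,g)=\E[(\Gamma^\circ,f)(\Gamma^\circ,g)\mid\cA]$, we conclude that on this event
\begin{equation}\label{bulk}
(\Gamma^\circ,\Delta\phi)\text{ is centered Gaussian given }\cA,\qquad\cC(\Delta\phi,g)=-2\pi\int\phi g .
\end{equation}

\medskip
\emph{Step 2: The covariance is $\Gr_A$.} Since $c(p,q)\ge0$, $\cC$ is a positive symmetric Radon measure on $\HH^2$. Its expectation is at most $\Gr+\pi^2/4$, so it does not charge the diagonal. Proposition \ref{bdry} passes to the limit and gives
\begin{equation}\label{hold}
\cC(f,g)\le C_D\,\cC(f_0,g)\int f\dist(\cdot,A)^\beta .
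\end{equation}
Using countable dense families, we may assume that \eqref{hold} and the identity in \eqref{bulk} hold for all admissible test functions at once. By \eqref{hold}, $\cC$ is carried by $O\times O$.

Let $g\ge0$ be supported in $O$. By \eqref{bulk} and Weyl's lemma, $\cC(\cdot,g)$ is a smooth nonnegative function on $O$ with Laplacian $-2\pi g$. So $v=\cC(\cdot,g)-\Gr_Ag$ is nonnegative and harmonic in $O$. By \eqref{hold} it tends to $0$ at every point of $A\cap\HH$. Extended by $0$, it is subharmonic in~$\HH$.

Fix $\zeta\in\HH$, and identify $\HH$ conformally with the unit disc so that $\zeta$ is the center. Let $f_k$ be smooth radial probability densities whose supports tend to the unit circle. Then $v(\zeta)\le\int vf_k\le\cC(f_k,g)$. For every deterministic test function $g_0\ge0$ we have
\[
\E\,\cC(f_k,g_0)\le\bigl(\Gr(f_k,f_k)\,\Gr(g_0,g_0)\bigr)^{1/2}\to0 ,
\]
and $g$ is dominated by one of countably many such $g_0$. Hence $v=0$, and $\cC=\Gr_A$.

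\medskip
\emph{Step 3: The set $A$ is the ALE.} For any test function $f$, we can make $\Gr_A(f-\Delta\phi,f-\Delta\phi)$ arbitrarily small by an $\cA$-measurable choice of $\phi\in C_c^\infty(O)$ from a countable family. By \eqref{bulk} and Step 2, given $\cA$, the field $\Gamma^\circ$ is centered Gaussian with covariance $\Gr_A$.

Let $f_{\zeta,r}$ be a fixed smooth radial probability density, rescaled to the disc of radius $r$ about $\zeta$. The nonnegative variable $(\Gr-\Gr_A)(f_{\zeta,r},f_{\zeta,r})$ has expectation $\frac{\pi^2}4\E(\sigma,f_{\zeta,r})^2\le\frac{\pi^2}4$. On the event $\zeta\in A$ it tends to infinity as $r\to0$, because $A$ is connected and so $\Gr_A(f_{\zeta,r},f_{\zeta,r})$ stays bounded. Thus $\PP(\zeta\in A)=0$, and $A$ has zero area. By (A1), $A=\ALE$.

\medskip
\emph{Step 4: We have $d'=d$.} The value $d'(\zeta,\zeta')$ depends only on the components containing $\zeta$ and $\zeta'$. For adjacent components it is odd or infinite, as their signs differ. We show first that it equals $1$.

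If not, there is a closed disc $D$ with $2D\subset\HH$ such that the following event $\mathcal B$ has positive probability: $A$ meets the interior of $D$, exactly two components meet $2D$, and $d'\ge3$ for them. Let $\phi$ be a fixed smooth bump function, translated and rescaled so that it equals $1$ within distance $2r$ of $\zeta\in D$ and vanishes beyond distance $3r$. Put $\psi=\Delta\phi$. Both $(\Gamma,\psi)$ and $(\tilde\Gamma,\psi)$ have variance $v_0=2\pi\int|\nabla\phi|^2$, which does not depend on $r$. The arcs enter $\tilde h$ with independent signs, so Fatou's lemma gives, on $\mathcal B$,
\begin{align*}
\E[(\tilde\Gamma,\psi)^2\mid\cA]&\ge\Gr_A(\psi,\psi)+\tfrac{3\pi^2}4(\sigma,\psi)^2,\\
\E[(\Gamma,\psi)^2\mid\cA]&=\Gr_A(\psi,\psi)+\tfrac{\pi^2}4(\sigma,\psi)^2 .
\end{align*}
Consequently
\[
\E\Bigl[\one_{\mathcal B}\int_D\bigl((\tilde\Gamma,\psi)^2-3(\Gamma,\psi)^2+2v_0\bigr)d\zeta\Bigr]\ge2\,\E\Bigl[\one_{\mathcal B}\int_D\bigl(v_0-\Gr_A(\psi,\psi)\bigr)d\zeta\Bigr].
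\]
For each of the two fields, the variables at centers more than $6r$ apart are independent. So the left side is $O(r)$. The integrand on the right is $2\pi$ times the Dirichlet energy of a function that agrees with $\phi$ on $A$. If $\dist(\zeta,A)\le r$, this function equals $1$ and $0$ on two continua of diameter at least $r$ within distance $4r$ of $\zeta$, and its energy is at least $c$. By (A2), on $\mathcal B$ the area of the set of such $\zeta\in D$, divided by $r$, tends to infinity. This is a contradiction.

Next we show that $d'(\zeta,\zeta')>0$ when $d(\zeta,\zeta')>0$. Let $f=f_{\zeta,r}-f_{\zeta',r}$. On the event that $A$ avoids $\operatorname{supp}f$, each separating arc contributes a factor $\cos(\pi/2)=0$, so
\[
\E\bigl[e^{\frac i2(\tilde\Gamma,f)}\mid\cA\bigr]=\one_{d'(\zeta,\zeta')=0}\;e^{-\Gr_A(f,f)/8}.
\]
For the Neumann field in (A4) the same holds with $d$ in place of $d'$. The two fields have the same law, and $d=0$ implies $d'=0$. By (A3), $A$ meets $\operatorname{supp}f$ with probability $O(r^{1/2})$, whereas $e^{-\Gr_A(f,f)/8}\ge e^{-\Gr(f,f)/8}\ge cr^{1/4}$. Hence $\PP(d'=0<d)=O(r^{1/4})$, and this probability is $0$.

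By (A2), $\zeta$ and $\zeta'$ are joined by a chain of $d(\zeta,\zeta')+1$ distinct components, consecutive ones being adjacent. The regions between the discrete arcs form a tree. In a coupling with almost sure convergence, for large $N$ our components correspond to distinct vertices of this tree, and consecutive ones are neighbors. Therefore $d'=d$. All subsequential limits agree, so the convergence in Theorem \ref{main} holds on the cylinders $G_N$.

\medskip
\emph{Step 5: Passage to the half-plane.} Take a subsequential local limit, along cylinders approaching the half-plane, of the two matchings together with the set $\mathcal V$ of vertices lying on arcs. It is invariant under horizontal translations, and the matchings have law $\mu\otimes\mu$. The set $\mathcal V$ consists of all arcs, and possibly of some doubly infinite paths. Choose the $G_N$ far enough along this subsequence. Since $\ALE$ has zero area, the mean density of $\mathcal V$ in rows $N$ to $2N$ tends to $0$. We claim that $\mathcal V$ contains no infinite path.

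By the mass transport principle, a path with a vertex distinguished in a translation covariant way meets each row in a finite set. So there are two kinds of infinite paths. Those of the first kind meet every row in a finite set. Those of the second kind are doubly infinite, and their intersection with each row is empty or unbounded in both directions.

If $\mathcal V$ contained paths of the first kind, their lowest leftmost vertices would have positive density in some row. Each such path meets all higher rows. By mass transport the density of $\mathcal V$ in those rows would be bounded below, which is impossible.

Suppose that $m_1\cup m_2$ has paths of the second kind, and consider the lowest row they meet. A subpath joining two vertices of this row confines any disjoint path that starts between them, and stays in or above the row, to a bounded region. Hence only one path of the second kind meets this row, and it visits its vertices there in monotone order. With the directions of Section 4 it runs either to the left or to the right. These two disjoint events are invariant under even translations, so each has probability $0$ or $1$. They are exchanged by swapping $m_1$ and $m_2$, so both have probability $0$.

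Thus all arcs are finite, and $\mathcal V$ is their union. We can now choose $G_N$ and a coupling with the half-plane in which, with probability tending to $1$, the arcs meeting the disc of radius $N^2$ about the origin coincide. This completes the proof. \qed

\section{Concluding remarks}

We have shown that the arcs of the free boundary double-dimer model converge to the ALE as a set, and that those which separate macroscopic regions correspond one-to-one to the arcs of the ALE. The proof shows that the limit consists of the level lines of the Dirichlet field obtained by orienting the arcs alternately.

We have not proved convergence in the stronger uniform metric on parametrized curves. Theorem \ref{main} leaves room for thin excursions that run along the limiting arcs or along the real axis. Excluding them seems to require estimates for partially explored arcs, up to the free boundary.

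It is worth noting that the exponent $2$ in Lemma \ref{gap}(b) is the one electrostatics predicts for gaps of charges $2$ and $-2$. Used once for each matching, it exactly offsets the $N^4$ pairs of faces in the proof of Proposition \ref{bdry}. This is why any positive Beurling exponent is enough, and why no crossing estimates are needed.

\end{document}
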